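\documentclass[reqno]{amsart}
\usepackage{amssymb,mdframed,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Aut}{\operatorname{Aut}}

\title[Almost flat manifolds bound]{Almost flat manifolds and resolution of singularities \\ \Small with applications to aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use an algorithm that repeatedly resolves the singularities of quotient orbifolds to prove that every closed almost flat manifold is a boundary, as conjectured by Farrell--Zdravkovska and Yau. More precisely, the mod $2$ fundamental class of an infranilmanifold vanishes in the homology of its holonomy group. The algorithm is functorial, so it applies to families over an orbifold. We deduce that the total space of an affine bundle of infranilmanifolds bounds over its base, and that every closed aspherical manifold of positive dimension with virtually polycyclic fundamental group is a boundary.
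\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Applications: almost flat manifolds}\label{sec:intro-flat}

We start with the geometric consequences of this work. They all follow from one statement about families of nilmanifolds, which is given in Section \ref{sec:intro-results}. Throughout, manifolds are smooth and (co)homology has coefficients in $\mb F_2$.

A closed connected manifold of positive dimension is \emph{almost flat} if, for every $\epsilon>0$, it has a Riemannian metric whose sectional curvature and diameter satisfy $|K|\cdot \mathrm{diam}^2<\epsilon$. By the theorems of Gromov and Ruh \cite{Gromov,Ruh}, these are exactly the \emph{infranilmanifolds} $\Gamma\backslash L$. Here $L$ is a simply connected nilpotent Lie group, $G\subset \Aut(L)$ is finite, and $\Gamma\subset L\rtimes G$ is a torsion-free cocompact discrete subgroup which surjects onto $G$. The group $G$ is the \emph{holonomy group}.

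Farrell and Zdravkovska \cite{FZ} conjectured that every almost flat manifold is a boundary, and the same problem was posed by Yau \cite{Yau}. We prove this conjecture.

\begin{thm}\label{thm:almost-flat}
Every almost flat manifold $M$ is the boundary of a compact manifold, which can be chosen so that the holonomy homomorphism of $M$ extends to it. If $M$ is oriented, then it is also the boundary of a compact oriented manifold.
\end{thm}

\begin{rem}
For flat manifolds, the conjecture is a theorem of Hamrick and Royster \cite{HR}, who built on work of Gordon \cite{Gordon}. Farrell and Zdravkovska proved it when $G$ has order two or acts faithfully on the centre of $L$, and Upadhyay \cite{Upadhyay} treated some further cyclic holonomy groups. Davis and Fang \cite{DF} proved it when the Sylow $2$-subgroups of $G$ are cyclic or generalized quaternion. Han, Huang and Zhang \cite{HHZ} have announced the spin$^c$ case. These are the strongest earlier results that we know of, and our proof does not rely on them.
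\end{rem}

Farrell and Zdravkovska also conjectured that the interior of the bounding manifold can be given a complete negatively curved metric of finite volume. Ontaneda \cite{Ontaneda} established the following statement for those almost flat manifolds which bound smoothly, so it now holds for all of them.

\begin{cor}
Every almost flat manifold is diffeomorphic to the cusp cross-section of a complete one-cusped Riemannian manifold of finite volume and pinched negative curvature. \qed
\end{cor}

\subsection{Applications: fibre bundles and aspherical manifolds}\label{sec:intro-aspherical}

The affine diffeomorphisms of $\Gamma\backslash L$ are those induced by the normalizer of $\Gamma$ in $\Aff(L)=L\rtimes\Aut(L)$. Our construction is compatible with them, which leads to a family version of the conjecture.

\begin{thm}\label{thm:bundle}
Let $M\to B$ be a fibre bundle over a closed manifold. Assume that the fibre is an infranilmanifold of positive dimension, and that the structure group consists of affine diffeomorphisms. Then the map $M\to B$ is null-bordant.
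\end{thm}

\begin{rem}
Such bundles describe the collapse of manifolds with bounded sectional curvature to a closed manifold of smaller dimension \cite{Fukaya}. Almost flat manifolds are those which collapse to a point.
\end{rem}

By allowing the base to be an orbifold, we can also pass from nilpotent to polycyclic groups.

\begin{thm}\label{thm:aspherical}
Every closed aspherical manifold of positive dimension with virtually polycyclic fundamental group is a boundary. In particular, every infrasolvmanifold of positive dimension is a boundary.
\end{thm}

\begin{rem}
For infrasolvmanifolds of dimension four, this is due to Thuong \cite{Thuong}.
\end{rem}

\subsection{Results: bordism over orbifolds}\label{sec:intro-results}

Let $L$ be a nontrivial simply connected nilpotent Lie group with Lie algebra $\mf l$. We write $e^v$ for the exponential of $v\in\mf l$. A \emph{nilmanifold} is a closed manifold $N$ on which $L$ acts transitively with discrete stabilizers. An \emph{affine action} of a Lie group $H$ on $N$ consists of a smooth action on $N$ and a smooth action on $\mf l$ by Lie algebra automorphisms, such that
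\[
h(e^vx)=e^{hv}\,hx \qquad (h\in H,\ v\in \mf l,\ x\in N).
\]
The group $H$ may be discrete, and need not be compact.

\begin{hyp}\label{hyp:main}
The Lie group $H$ acts affinely on $N$, and acts smoothly, properly and cocompactly on a manifold $Q$ without boundary. For each $q\in Q$, the stabilizer $H_q$ is finite, acts freely on $N$, and acts faithfully on $\mf l$.
\end{hyp}

The quotient $M=(N\times Q)/H$ is then a closed manifold. It fibres over the orbifold $Q/\!/H$, and the fibre over $q$ is an infranilmanifold with holonomy group $H_q$. Writing $Q_{hH}=EH\times_H Q$ for the Borel construction, we have a map
\begin{equation}\label{eq:classifying}
M\simeq (N\times Q)_{hH}\to Q_{hH}.
\end{equation}

\begin{thm}\label{thm:main}
Under Hypothesis \ref{hyp:main}, the fundamental class of $M$ maps to zero in $H_*(Q_{hH})$. Moreover, the map \eqref{eq:classifying} is null-bordant.
\end{thm}

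\subsection{Methods of proof}

Our argument has a parallel in the work of Abouzaid and Bai \cite{AB}. They construct bordisms of manifolds by first constructing orbifolds, and then removing the singularities by an algorithm which is governed by the isotropy representations. Because the algorithm is functorial, its local steps fit together. Their theorems need complex structures in the directions normal to the singular strata. Our normal representations are real, so blowing up and passing to the coarse space now turns each singular stratum into a new boundary component. The problem is to show that these components cancel, and we do so in three steps.

In the first step, after passing to an odd cover, a central translation of order two exhibits $M$ as the boundary of an orbifold with isotropy of order at most two. Resolving this orbifold expresses the class of $M$ in terms of its singular locus. Such translations were already used in \cite{Gordon,HR,FZ,DF}, and the relation which results is that of Conner and Floyd \cite{CF}.

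In the second step, we exchange one singular locus $F$ for others. An involution $g$ acts along $F$ by translations, and we consider the deepest layer $W$ of a central series on which it acts nontrivially. Sweeping $F$ along $W$ produces a closed manifold with a reflection whose fixed locus is $F$. We then resolve the quotient by this reflection. The idea of iterating over fixed loci and centralizers goes back to \cite{Gordon,HR}, where every involution is a translation. In a nilpotent group such translations need not exist, since $W$ need not have an invariant abelian subspace. The reflection exists even when $W$ generates a Heisenberg algebra.

In the third step, we prove that the exchanges terminate. Each of them either enlarges an elementary abelian subgroup of a stabilizer, or produces a new independent character of that subgroup.

\subsection{Outlook and further context}

The faithfulness assumption in Hypothesis \ref{hyp:main} cannot be dropped: the antipodal action on the circle gives the generator of $H_1(B\mb Z/2)$. Our method concerns mod $2$ characteristic numbers. It does not decide which spin structures on an almost flat manifold bound.

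\subsection{Outline of the paper}

Section \ref{sec:prelim} collects the facts about nilmanifolds that we need. The remaining sections follow the steps described above.
\begin{itemize}
\item In Section \ref{sec:blowup}, we resolve orbifolds with isotropy of order two, and deduce a vanishing criterion.
\item In Section \ref{sec:exchange}, we construct the exchange of singular loci.
\item In Section \ref{sec:algorithm}, we assemble the algorithm and prove Theorem \ref{thm:main}.
\item Section \ref{sec:applications} contains the proofs of Theorems \ref{thm:almost-flat}, \ref{thm:bundle} and \ref{thm:aspherical}.
\end{itemize}

\section{Families of nilmanifolds}\label{sec:prelim}

\subsection{Rational structures and affine actions}

Let $\Lambda_x\subset L$ be the stabilizer of $x\in N$, and let $\mf l=\mf l^{(1)}\supset \mf l^{(2)}\supset\cdots$ be the lower central series. We recall some results of Malcev, for which we refer to \cite[Chapter 5]{CG}. The $\mb Q$-span of $\log\Lambda_x$ is a rational form of the Lie algebra $\mf l$. We say that a subspace or a linear map is \emph{rational at $x$} if it is defined over this form. The centre of $\mf l$ and the ideals $\mf l^{(k)}$ are rational. A subalgebra $\mf p$ is rational at $x$ if and only if the orbit $\exp(\mf p)x$ is compact.

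Since $\Lambda_{lx}=l\Lambda_xl^{-1}$, a subspace which is rational at $x$ and normalized by $l\in L$ is also rational at $lx$.

Suppose that $H$ acts affinely on $N$. We write $h(l)$ for the induced action on $L$. The action of $L$ gives an $H$-equivariant trivialization $TN\cong N\times \mf l$.

\begin{lemma}\label{lem:rational}
Let $x\in N$.
\begin{enumerate}
\item Every $h\in H$ acts on $\mf l^{(k)}/\mf l^{(k+1)}$ by a map which is rational at $x$.
\item Suppose that $g\in H$ satisfies $g^2=1$ and $gx=e^vx$, where $\ad v$ commutes with $g$. Then the action of $g$ on $\mf l$ is rational at $x$. If $P\subset L$ is a $g$-invariant subgroup centralized by $e^v$, then $g$ preserves $P\cap\Lambda_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $hx=e^vx$. Then $h(\Lambda_x)=\Lambda_{hx}=e^v\Lambda_xe^{-v}$. The automorphism $\theta=e^{-\ad v}\circ h$ therefore preserves $\Lambda_x$, and is rational. It agrees with $h$ on $\mf l^{(k)}/\mf l^{(k+1)}$, which proves (1).

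For $h=g$ as in (2), we have $\theta^2=e^{-2\ad v}$. Taking the logarithm of this unipotent map shows that $\ad v$ is rational, and hence so is $g=e^{\ad v}\circ\theta$. Finally, $\theta$ and $g$ agree on $P$.
\end{proof}

\subsection{Fundamental classes}

Let a Lie group $C$ act properly and cocompactly on a manifold $R$, with finite stabilizers. Let $Y$ be a closed $C$-manifold such that $C$ acts freely on $Y\times R$. We denote by
\[
[Y]\in H_*(R_{hC})
\]
the image of the fundamental class of the closed manifold $(Y\times R)/C$. Components of different dimensions are allowed. The first assertion of Theorem \ref{thm:main} is that $[N]=0$ in $H_*(Q_{hH})$.

Let $Z(L)$ be the centre of $L$. The \emph{central torus} $Z(L)/(Z(L)\cap \Lambda_x)$ is independent of $x$, has positive dimension, and acts freely on $N$.

\begin{lemma}\label{lem:odd}
To prove that $[N]=0$, we may assume that the central torus contains an element $s$ of order two whose action on $N$ commutes with $H$.
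\end{lemma}

\begin{proof}
The group $H$ permutes the elements of order two in the central torus, and their number is odd. One of them therefore has a stabilizer $H_0$ of odd index. Hypothesis \ref{hyp:main} holds for $H_0$, and $(N\times Q)/H_0\to M$ is a cover of odd degree. So the map $Q_{hH_0}\to Q_{hH}$ takes $[N]$ to $[N]$.
\end{proof}

We fix such an element $s$ in Sections \ref{sec:exchange} and \ref{sec:algorithm}.

\section{Resolving orbifolds with isotropy of order two}\label{sec:blowup}

\subsection{Blow-ups}

Let $\delta$ be an involution of a compact manifold $Z$ which is free on $\partial Z$, and let $\nu$ be the normal bundle of its fixed locus $Z^\delta$. The real blow-up of $Z$ replaces $Z^\delta$ by the projective bundle $\mb P(\nu)$; in particular, it deletes fixed components of codimension zero. The involution lifts to the blow-up. The lift is a reflection along $\mb P(\nu)$ and is free elsewhere. The coarse space of the blown-up orbifold is thus a compact manifold with boundary
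\[
(\partial Z/\delta)\sqcup\mb P(\nu).
\]

This manifold can be identified with the quotient by $\delta$ of the complement of an open tubular neighbourhood of $Z^\delta$. It therefore maps to the Borel construction $Z_{h\delta}$. On $\mb P(\nu)$, this is the map to $Z^\delta\times B\mb Z/2$ given by the projection and the tautological line bundle. We recover the following relations, which are due to Conner and Floyd \cite{CF}.

\begin{lemma}\label{lem:resolution}
If $Z$ is closed, then $[Z]=[\mb P(\nu\oplus\mb R)]$ and $[\mb P(\nu)]=0$ in $H_*(Z_{h\delta})$.
\end{lemma}

\begin{proof}
Apply the resolution to $Z\times[-1,1]$ with the involution $(\delta,-1)$, and to $Z$ itself.
\end{proof}

\subsection{A vanishing criterion}

Let $C$, $R$ and $Y$ be as in Section \ref{sec:prelim}, and let $\delta$ be an involution of $Y$ which commutes with $C$. Assume that there is an equivariant trivialization $TY\cong Y\times V$, where $V$ is a representation of $C\times\langle\delta\rangle$. For $c\in C$ with $c^2=1$, let $C_c$ be its centralizer, and set
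\[
Y_c=\{y\in Y \mid \delta y=cy\},\qquad Z_c=(Y_c\times R^c)/C_c .
\]

The involution $\delta$ acts on $Z=(Y\times R)/C$. The orbit of $(y,q)$ is fixed exactly when $(\delta y,q)=(cy,cq)$ for some $c\in C$. Since the action of $C$ is free and proper, $c$ is unique, satisfies $c^2=1$, and depends continuously on $(y,q)$. Nearby solutions of $c^2=1$ in a Lie group are conjugate. We obtain a decomposition into open and closed subsets
\begin{equation}\label{eq:fixed}
Z^\delta=\coprod_{c} Z_c ,
\end{equation}
indexed by conjugacy classes. In particular each $Z_c$ is a closed manifold, and defines a class $[Y_c]\in H_*((R^c)_{hC_c})$. For $c=1$, this is the class $[Y^\delta]\in H_*(R_{hC})$.

\begin{prop}\label{prop:criterion}
Assume that $[Y_c]=0$ for every $c\in C$ of order two.
\begin{enumerate}
\item If $\delta$ acts freely on $Y$, then $[Y]=0$.
\item If $\delta$ acts nontrivially on $V$, then $[Y^\delta]=0$.
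\end{enumerate}
\end{prop}

\begin{proof}
We evaluate the relations of Lemma \ref{lem:resolution} on classes pulled back by the map
\[
Z_{h\delta}\simeq (Y\times R)_{h(C\times\langle\delta\rangle)}\to R_{hC}\times B\langle\delta\rangle .
\]
The group $C_c\times\langle\delta\rangle$ is the product of $C_c$ with the subgroup $\langle c\delta\rangle$, which acts trivially on $Y_c\times R^c$. On $Z_c\times B\mb Z/2$, the above map thus factors through $(R^c)_{hC_c}\times B\langle c\delta\rangle$. So our classes restrict to polynomials in the generator $t\in H^1(B\mb Z/2)$, with coefficients pulled back from $(R^c)_{hC_c}$.

The normal bundle $\nu_c$ of $Z_c$ is also pulled back from $(R^c)_{hC_c}$. Indeed, it comes from the $(-1)$-eigenbundle of $c\delta$ on $V\oplus (TR/\mathrm{Lie}\,C)|_{R^c}$.

For a vector bundle $\xi$ of rank $d\geq 1$, integration along the fibres of $\mb P(\xi)$ takes $t^{d-1+j}$ to the dual Stiefel--Whitney class $\bar w_j(\xi)$. The integral of any of our classes over $\mb P(\nu_c)$ or $\mb P(\nu_c\oplus\mb R)$ is therefore the value of some cohomology class on $[Y_c]$. By assumption, it vanishes for $c\neq 1$.

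In case (1), $Z_1$ is empty, so the first relation shows that every class in $H^*(R_{hC})$ vanishes on $[Y]$. In case (2), the bundle $\nu_1$ has constant rank $d\geq 1$. For $\alpha\in H^*(R_{hC})$, the second relation gives
\[
0=\int_{\mb P(\nu_1)}\alpha\,t^{d-1}=\langle\alpha,[Y^\delta]\rangle. \qedhere
\]
\end{proof}

\section{Exchanging singular loci}\label{sec:exchange}

\subsection{Statements and definitions}

We work under Hypothesis \ref{hyp:main}. A finite elementary abelian $2$-subgroup $\Omega\subset H$ decomposes $\mf l$ into weight spaces $\mf l_\chi$, indexed by the characters $\chi:\Omega\to\{\pm1\}$. We call their elements \emph{weight vectors}. We write $\mf l^\Omega$ for the fixed subalgebra, and use the same notation for other fixed subspaces.

The next definition records what we need to know about a singular locus. The set $\mc B$ remembers the directions along which it has been swept.

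\begin{defn}\label{defn:datum}
A \emph{singular datum} is a tuple $(\Omega,\mf f,\mc B,F)$ consisting of:
\begin{itemize}
\item an elementary abelian $2$-subgroup $\Omega\subset H$, such that $Q^\Omega$ is nonempty and cocompact under the centralizer $C$ of $\Omega$;
\item a $C$-invariant subalgebra $\mf f\subset\mf l$ which contains $\mf l^\Omega$;
\item a finite set $\mc B$ of $C$-invariant subalgebras of $\mf l$, with $\mf l\in\mc B$;
\item a $C$-invariant subset $F\subset N$ which is a finite union of compact $\exp(\mf f)$-orbits.
\end{itemize}
A weight vector $w$ is \emph{admissible} if each member of $\mc B$ contains $w$ or commutes with $w$. We require that:
\begin{enumerate}
\item[(D1)] any two members of $\mc B$ are nested or commute, and each member is normalized by $\mf f$ and is rational at every point of $F$;
\item[(D2)] if $x\in F$, if $w$ is admissible, and if $e^wx=x$, then $e^{w/2}x\in F$;
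\item[(D3)] there is an element $g_0\in\Omega$ such that $g_0x=sx$ for all $x\in F$.
\end{enumerate}
The datum is \emph{essential} if $[F]\neq 0$ in $H_*((Q^\Omega)_{hC})$.
\end{defn}

Since $\Omega$ lies in a stabilizer $H_q$, it acts freely on $N$ and faithfully on $\mf l$.

\begin{lemma}\label{lem:start}
If $[N]\neq0$, then there is an essential singular datum.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:criterion}(1) with $(C,R,Y,\delta)=(H,Q,N,s)$. We obtain $c\in H$ of order two such that $F=\{x\in N\mid sx=cx\}$ has nonzero class. Set $\Omega=\langle c\rangle$, $\mf f=\mf l^c$ and $\mc B=\{\mf l\}$. The closed submanifold $F$ is invariant under $\exp(\mf f)$ and has tangent space $\mf f$, so its components are orbits. Conditions (D1) and (D3) are clear. For $x$ and $w$ as in (D2), we have
\[
c\,e^{w/2}x=e^{\pm w/2}sx=s\,e^{w/2}x. \qedhere
\]
\end{proof}

\begin{defn}\label{defn:pivot}
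A \emph{pivot} for a singular datum is a nontrivial element $g\in\Omega$ which acts trivially on $\mf f$ and has the following property. For every $x\in F$ there is $v\in\mf l$ with $gx=e^vx$, such that $\ad v$ commutes with $g$, annihilates $\mf f$, and preserves each member of $\mc B$.
\end{defn}

If $F$ is nonempty, then the element $g_0$ of (D3) is a pivot. It is nontrivial because $s$ acts freely, it acts trivially on $\mf f$ by differentiating (D3), and $v$ can be chosen central.

The main result of this section is the following.

\begin{prop}\label{prop:exchange}
Let $(\Omega,\mf f,\mc B,F)$ be an essential singular datum with a pivot $g$. There exist a character $\chi$ with $\chi(g)=-1$, a subspace $W\subset \mf l_\chi$, an element $c\in C$ of order two, and an essential singular datum $(\Omega',\mf f',\mc B',F')$ with
\[
\Omega'=\langle\Omega,c\rangle,\qquad \mf f'=(\mf f\oplus W)^{cg},\qquad \mc B'=\mc B\cup\{W+[W,W]\},
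\]
such that:
\begin{enumerate}
\item $[v,W]=0$ whenever $\ad v$ commutes with $g$ and preserves each member of $\mc B$;
\item $W$ normalizes each member of $\mc B'$;
\item for every $y\in F'$ there are $x\in F$ and $w\in W$ with
\begin{equation}\label{eq:new-point}
y=e^wx,\qquad cy=e^{-w}x.
\end{equation}
\end{enumerate}
\end{prop}

We fix the datum and the pivot for the rest of this section.

\subsection{The normal direction}

\begin{lemma}\label{lem:W}
There are a character $\chi$ with $\chi(g)=-1$ and a nonzero $C$-invariant subspace $W\subset\mf l_\chi$, such that:
\begin{enumerate}
\item $[v,W]=0$ whenever $\ad v$ commutes with $g$ and preserves each member of $\mc B$;
\item each member of $\mc B$ contains $W$ or commutes with $W$;
\item $W$ is rational at every point of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
By faithfulness, $g$ acts nontrivially on $\mf l\in\mc B$. Choose a member $\mf b\in\mc B$ which is minimal under inclusion among those on which $g$ acts nontrivially. Let $k$ be the largest integer such that $g$ acts nontrivially on $\mf b\cap\mf l^{(k)}$, and let $U$ be the $(-1)$-eigenspace of $g$ in $\mf b\cap\mf l^{(k)}$. This subspace is nonzero and $C$-invariant, and $U\cap\mf l^{(k+1)}=0$. Choose $\chi$ so that $W=U\cap\mf l_\chi$ is nonzero. As $\Omega$ is central in $C$, the subspace $W$ is $C$-invariant.

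If $\ad v$ commutes with $g$ and preserves $\mf b$, then
\begin{equation}\label{eq:deepest}
[v,U]\subset U\cap\mf l^{(k+1)}=0.
\end{equation}
This proves (1). Assertion (2) is clear for the members which contain $\mf b$ or commute with it. By (D1), any other member is properly contained in $\mf b$. It is then fixed pointwise by $g$, and commutes with $W$ by Equation \eqref{eq:deepest}.

Let $x\in F$. By (D1) and Lemma \ref{lem:rational}(2), the subspace $U$ is rational at $x$. It maps injectively and equivariantly to $\mf l^{(k)}/\mf l^{(k+1)}$, whose weight spaces are rational by Lemma \ref{lem:rational}(1). Since $W$ is the preimage of one of them, (3) follows.
\end{proof}

Lemma \ref{lem:W}(1) gives $[\mf f,W]=0$. Because $W$ lies in a single weight space, we also have $[W,W]\subset\mf l^\Omega\subset\mf f$. It follows that
\[
\mf w=W+[W,W]\qquad\text{and}\qquad \mf p=\mf f\oplus W
\]
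are $C$-invariant subalgebras, which are rational at every point of $F$. By (D1) and Lemma \ref{lem:W}(2), the algebra $\mf p$ normalizes each member of $\mc B'=\mc B\cup\{\mf w\}$. We set
\[
P=\exp(\mf p)=\exp(W)\exp(\mf f).
\]

\subsection{Reflections}

A \emph{reflection} of a $P$-orbit in $N$ is a self-map $\rho$ of the orbit such that $\rho(py)=g(p)\rho(y)$ for all $p\in P$. Two reflections which agree at one point are equal.

Let $x\in F$. The orbit $Px$ is compact. The vector $v$ of Definition \ref{defn:pivot} commutes with $\mf f$, and it commutes with $W$ by Lemma \ref{lem:W}(1). By Lemma \ref{lem:rational}(2), the element $g$ therefore preserves $P\cap\Lambda_x$, and
\[
\rho_x(px)=g(p)x
\]
is a well-defined involution of $Px$. It is the unique reflection which fixes $x$. Since $g$ acts trivially on $\mf f$, it depends only on the $\exp(\mf f)$-orbit of $x$, so only finitely many reflections arise in this way. Different reflections may share an orbit. We keep them apart by defining
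\[
Y=\{(y,\rho)\mid \rho=\rho_x\text{ and } y\in Px\text{ for some }x\in F\}.
\]
This is a finite disjoint union of compact $P$-orbits, and so is a closed manifold.

For $a\in C$ we have $a\rho_xa^{-1}=\rho_{ax}$. We obtain an action of $C$ on $Y$, and a commuting involution $\delta$, by the formulas
\[
a(y,\rho)=(ay,a\rho a^{-1}),\qquad \delta(y,\rho)=(\rho(y),\rho).
\]
The projection $Y\to N$ is $C$-equivariant, so $C$ acts freely on $Y\times Q^\Omega$. The action of $P$ gives an equivariant trivialization $TY\cong Y\times\mf p$, in which $\delta$ acts on $\mf p$ as $g$.

\begin{lemma}\label{lem:fixed-locus}
The projection to $N$ identifies $Y^\delta$ with $F$.
\end{lemma}

\begin{proof}
The map $x\mapsto(x,\rho_x)$ embeds $F$ in $Y^\delta$. Every point of $Y$ has the form $(e^wx,\rho_x)$ with $x\in F$ and $w\in W$. If this point is fixed, then $e^{2w}x=x$. The vector $2w$ is admissible by Lemma \ref{lem:W}(2), so $y=e^wx$ lies in $F$ by (D2). Since $\rho_x$ fixes $y$, it equals $\rho_y$.
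\end{proof}

\subsection{Proof of Proposition \ref{prop:exchange}}

The class $[Y^\delta]=[F]$ is nonzero, and $\delta$ acts nontrivially on $\mf p$. By Proposition \ref{prop:criterion}(2), applied with $R=Q^\Omega$, there is $c\in C$ of order two with $[Y_c]\neq0$. Define $\Omega'$, $\mf f'$ and $\mc B'$ as in the statement. The centralizer of $\Omega'$ is $C_c$. It acts cocompactly on $Q^{\Omega'}=R^c$, because $Z_c$ is compact and nonempty. It preserves $\mf f'$ and the members of $\mc B'$, and we have $\mf l^{\Omega'}\subset\mf f'$.

The manifold $Y_c$ is the fixed locus of $c\delta$. It is invariant under $\exp(\mf f')$ and has tangent space $\mf f'$. Each of its components is therefore a compact $\exp(\mf f')$-orbit, and embeds in $N$. Let $m(y)$ be the number of points of $Y_c$ which lie over $y\in N$, and set
\[
F'=\{y\in N\mid m(y)\text{ is odd}\}.
\]
This is a $C_c$-invariant finite union of compact $\exp(\mf f')$-orbits. The projection is an equivariant covering from $Y_c$ onto its image, with degree $m$. Hence $[F']=[Y_c]\neq0$.

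Assertions (1) and (2) have been established above. For (3), write a point of $Y_c$ over $y$ as $(e^wx,\rho_x)$. It remains to check the three conditions of Definition \ref{defn:datum}.

\medskip
\noindent\emph{Condition (D1).} By Lemma \ref{lem:W}(2), each member of $\mc B$ contains $\mf w$ or commutes with it. The members of $\mc B'$ are normalized by $\mf p\supset\mf f'$ and are rational along $F$. They are thus rational along $PF\supset F'$.

\medskip
\noindent\emph{Condition (D3).} For $y$ as in Equation \eqref{eq:new-point}, we have $g_0y=s\,e^{\chi(g_0)w}x$. If $\chi(g_0)=1$, this says that $g_0y=sy$. If $\chi(g_0)=-1$, it says that $g_0y=scy$, and hence $cg_0y=sy$. So either $g_0$ or $cg_0$ has the required property on all of $F'$.

\medskip
\noindent\emph{Condition (D2).} We first observe that a point $(y,\rho)\in Y$ lies in $Y_c$ as soon as $\rho(y)=cy$. Indeed, $\rho$ and $c\rho c^{-1}$ are then reflections of the same orbit, and both take $cy$ to $y$.

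Let $w'$ be admissible for the new datum, and suppose that $e^{w'}y=y$. Put $u=e^{w'/2}$, so that $u^{-1}y=uy$. Both $c$ and $g$ take $u$ to $u^{\pm1}$, because $w'$ is a weight vector for $\Omega'$. We claim that $m(uy)=m(y)$. There are two cases.

Suppose that $w'\in\mf w$. Then $y$ and $uy$ lie in the same $P$-orbit. If $\rho$ is a reflection of this orbit with $c\rho(y)=y$, then $c\rho(uy)=u^{\pm1}y=uy$. The same argument applies with $y$ and $uy$ interchanged, which proves the claim.

Suppose instead that $w'$ commutes with $\mf w$, and write $B=\exp(\mf w)$. The points of $Y$ over $y$ are the pairs $(y,\rho_x)$ with $x\in F\cap By$. For such $x$ and for $b\in B$, we have:
\begin{itemize}
\item if $bx\in F$, then $\rho_{bx}=\rho_x$ if and only if $g(b)x=bx$;
\item if $bx=y$, then $(y,\rho_x)\in Y_c$ if and only if $g(b)x=cy$.
\end{itemize}
The same description holds over $uy$. Now $u$ commutes with $B$, so $u^2$ fixes the orbits $By$ and $Buy$ pointwise. The vector $w'$ is also admissible for the original datum. By (D2) for that datum, $x\mapsto ux$ is a bijection from $F\cap By$ to $F\cap Buy$. It respects the first relation because $u$ commutes with $B$. It respects the second because, in addition, $ucy=cu^{\pm1}y=cuy$. This proves the claim, and with it (D2). \qed

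\section{From orbifolds to manifolds}\label{sec:algorithm}

An exchange need not enlarge $\Omega$ or decrease the dimension of $F$. We now introduce an invariant which measures progress in all cases.

\subsection{Frames}

\begin{defn}\label{defn:frame}
A \emph{frame of length $r$} for a singular datum consists of nontrivial elements $c_1,\dots,c_r\in\Omega$, linearly independent characters $\chi_1,\dots,\chi_r$ of $\Omega$, and subspaces $W_i\subset\mf l_{\chi_i}$, such that:
\begin{enumerate}
\item $c_i$ acts trivially on $\mf f$, and $c_ix\in\exp(W_i)x$ for all $x\in F$;
\item $W_i$ commutes with $\mf f$ and with $W_j$ for $j\neq i$, and normalizes each member of $\mc B$.
\end{enumerate}
\end{defn}

Independence is understood over $\mb F_2$, so that $r$ is at most the rank of $\Omega$. The elements $c_i$ need not be distinct. The empty frame is allowed.

The next lemma plays the role of the combinatorial step in \cite{HR}. Its proof is close to the argument showing that the matrices which describe Bott towers are triangular \cite{MP}.

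\begin{lemma}\label{lem:sink}
Given a frame for an essential singular datum, there is a pivot $g$ such that $\chi_i(g)=1$ for all $i$.
\end{lemma}

\begin{proof}
For the empty frame, take $g=g_0$. Otherwise, form the directed graph on $\{1,\dots,r\}$ which has an arrow $j\to i$ when $\chi_i(c_j)=-1$, allowing loops. Suppose that some vertex $j$ has no outgoing arrow. Then $c_j$ fixes every $W_i$ pointwise, including $W_j$, and Definition \ref{defn:frame} shows that it is a pivot.

If there is no such vertex, the graph has a directed cycle. Let $J$ be the vertex set of a shortest one. Any further arrow between vertices of $J$ would produce a shorter cycle, so each $i\in J$ receives exactly one arrow from $J$. The product $a=\prod_{j\in J}c_j$ thus satisfies $\chi_i(a)=-1$ for all $i\in J$. In particular, $a\neq1$.

Choose $x\in F$, and write $c_jx=e^{v_j}x$ with $v_j\in W_j$. The $v_j$ are commuting weight vectors. Applying the elements $c_j$ one after another gives $ax=e^vx$, where $v=\sum_{j\in J}\pm v_j$. Since $av=-v$, we find
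\[
a\,e^{v/2}x=e^{-v/2}e^vx=e^{v/2}x .
\]
This is impossible, because $\Omega$ acts freely on $N$.
\end{proof}

\begin{lemma}\label{lem:extend}
Consider an essential singular datum with a frame of length $r$, and apply Proposition \ref{prop:exchange} with a pivot $g$ as in Lemma \ref{lem:sink}. If $\Omega'=\Omega$, then the new datum has a frame of length $r+1$.
\end{lemma}

\begin{proof}
By assumption $c\in\Omega$. Let $y\in F'$, and choose $x$ and $w$ as in Equation \eqref{eq:new-point}. We have
\[
e^{-w}x=cy=e^{\chi(c)w}\,cx .
\]
If $\chi(c)=-1$, then $cx=x$, which contradicts freeness. So $\chi(c)=1$, and consequently $\mf f'=\mf f^c$. Keep $\chi_i$ and $W_i$ for $i\leq r$, and set
\[
c_i'=\begin{cases}c_i&\text{if }\chi(c_i)=1,\\ c\,c_i&\text{if }\chi(c_i)=-1,\end{cases}
\qquad (c'_{r+1},\chi_{r+1},W_{r+1})=(c,\chi,W).
\]
The elements $c_i'$ are nontrivial, since $\chi(cc_i)=-1$ in the second case. They all act trivially on $\mf f^c$. The characters remain independent, because $\chi(g)=-1$ while $\chi_i(g)=1$ for $i\leq r$.

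For $i\leq r$, the subspace $W_i$ is fixed pointwise by $g$ and normalizes each member of $\mc B$. It commutes with $W$ by Proposition \ref{prop:exchange}(1). Together with $[\mf f,W]=0$ and Proposition \ref{prop:exchange}(2), this gives condition (2) of Definition \ref{defn:frame}.

For condition (1), note that $cy=e^{-2w}y$. For $i\leq r$, write $c_ix=e^{v_i}x$ with $v_i\in W_i$. Then
\[
c_iy=e^{v_i}e^{\chi(c_i)w}x.
\]
If $\chi(c_i)=1$, this equals $e^{v_i}y$. Otherwise it equals $e^{v_i}cy$, so that $cc_iy=e^{\pm v_i}y$.
\end{proof}

\subsection{The algorithm}

\leavevmode

\begin{mdframed}
\textbf{ALGORITHM: Resolution and exchange}
\end{mdframed}

\noindent\underline{\it Input:} An essential singular datum with a frame.

\smallskip
\noindent\underline{\it Step 1} Choose a pivot using Lemma \ref{lem:sink}.

\smallskip
\noindent\underline{\it Step 2} Apply Proposition \ref{prop:exchange} to obtain a new essential singular datum.

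\smallskip
\noindent\underline{\it Step 3} If $\Omega$ has grown, equip the new datum with the empty frame. Otherwise, equip it with the longer frame of Lemma \ref{lem:extend}. \qed

\begin{proof}[Proof of Theorem \ref{thm:main}]
Make the reduction of Lemma \ref{lem:odd}, and suppose that $[N]\neq0$. Lemma \ref{lem:start} provides an essential singular datum, which we equip with the empty frame. The output of the algorithm is again a valid input, so it can be repeated indefinitely. Each repetition strictly increases the pair $(|\Omega|,r)$ in the lexicographic order. However, $\Omega$ lies in a stabilizer $H_q$, and the orders of these groups are bounded because the action on $Q$ is proper and cocompact. Moreover, $r$ is at most the rank of $\Omega$. This contradiction shows that $[N]=0$.

The tangent bundle of $M$ is pulled back under \eqref{eq:classifying} from the bundle on $Q_{hH}$ associated to $\mf l\oplus(TQ/\mathrm{Lie}\,H)$. Any product of Stiefel--Whitney classes of $M$ with a class from $Q_{hH}$ is thus itself pulled back from $Q_{hH}$, and vanishes on the fundamental class. These numbers determine the unoriented bordism class of a map \cite[Section 17]{CF}, so \eqref{eq:classifying} is null-bordant.
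\end{proof}

\section{Applications}\label{sec:applications}

For a lattice $\Lambda\subset L$, we regard $N=\Lambda\backslash L$ as a nilmanifold through the action $l\cdot\Lambda x=\Lambda xl^{-1}$. An affine map $x\mapsto a\,\alpha(x)$ of $L$ which normalizes $\Lambda$ acts affinely on $N$ in the sense of Section \ref{sec:intro-results}. It acts on $\mf l$ through its linear part $\alpha\in\Aut(L)$.

\subsection{Almost flat manifolds and their bundles}

Let $\Gamma\backslash L$ be an infranilmanifold. The subgroup $\Lambda=\Gamma\cap L$ is a lattice in $L$. The holonomy group $G=\Gamma/\Lambda$ acts faithfully on $\mf l$. It acts freely on $N=\Lambda\backslash L$, because $\Gamma$ is torsion-free.

\begin{proof}[Proof of Theorem \ref{thm:almost-flat}]
By the Gromov--Ruh theorem, we may write $M=N/G$. Theorem \ref{thm:main}, with $H=G$ and $Q$ a point, shows that the holonomy map $M\to BG$ is null-bordant.

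Suppose that $M$ is oriented. Its Pontryagin numbers vanish, since it is finitely covered by the parallelizable manifold $N$, and we have just shown that its Stiefel--Whitney numbers vanish. By Wall's theorem \cite{Wall}, these numbers determine the oriented bordism class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
Let $H$ be the quotient by $\Lambda$ of the normalizer of $\Gamma$ in $\Aff(L)$. This Lie group acts affinely on $N$, and $H/G$ is the group of affine diffeomorphisms of the fibre $N/G$. Let $Q\to B$ be the principal $H/G$-bundle associated to $M$. The action of $H$ on $Q$ is proper and cocompact, every stabilizer equals $G$, and $M=(N\times Q)/H$. The result follows from Theorem \ref{thm:main} by composing with $Q_{hH}\to B$.
\end{proof}

\subsection{Aspherical manifolds}

Let $\Gamma$ be a nontrivial torsion-free virtually polycyclic group, and let $\Lambda$ be its Fitting subgroup, i.e.\ its largest nilpotent normal subgroup. We use the following standard facts \cite{Segal}. The group $\Lambda$ is nontrivial, and it is a lattice in a simply connected nilpotent Lie group $L$, to which its automorphisms extend uniquely. The quotient $K=\Gamma/\Lambda$ is finitely generated and virtually abelian. Finally, the Fitting subgroup of a polycyclic group contains its own centralizer. The next lemma is also well known.

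\begin{lemma}\label{lem:fitting}
The kernel of the conjugation action of $\Gamma$ on $\mf l/[\mf l,\mf l]$ is $\Lambda$.
\end{lemma}

\begin{proof}
Let $D$ be the centralizer of $\Lambda$, and let $D_0$ be its intersection with a polycyclic normal subgroup of finite index in $\Gamma$. The Fitting subgroup of $D_0$ lies in $\Lambda$. It is therefore central in $D$, and so equals $D_0$. Thus the centre of $D$ has finite index. By Schur's theorem $[D,D]$ is finite, hence trivial. So $D$ is abelian and normal, and equals the centre of $\Lambda$.

The kernel $\Gamma_1$ in the statement contains $\Lambda$, and acts unipotently on $\mf l$. The group $\Gamma_1/D$ is thus nilpotent and acts unipotently on the free abelian group $D$. It follows that $\Gamma_1$ is nilpotent. Being normal, it equals $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Let $\Gamma$ be the fundamental group of the manifold, which is nontrivial and torsion-free. Stiefel--Whitney numbers are homotopy invariant by Wu's formula, and determine the bordism class by Thom's theorem. It suffices to construct one closed aspherical manifold with fundamental group $\Gamma$ which bounds.

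Choose a proper cocompact isometric action of $K$ on some $\mb R^k$. The Seifert construction of Kamishima, Lee and Raymond \cite{KLR} provides a smooth action of $\Gamma$ on $L\times\mb R^k$ which covers this action, maps fibres to fibres by elements of $\Aff(L)$, and restricts on $\Lambda$ to left translation. This action is proper and cocompact. It is free because $\Gamma$ is torsion-free, so its quotient $M$ is a closed aspherical manifold with fundamental group $\Gamma$.

Let $N=\Lambda\backslash L$, and let $A$ be its Lie group of affine diffeomorphisms. We have $M=(N\times\mb R^k)/K$, where $K$ acts freely by
\[
\kappa(x,z)=(a(\kappa,z)x,\kappa z)
\]
for a smooth cocycle $a:K\times\mb R^k\to A$. Let $H=A\times K$ act on $N$ through $A$, and on $Q=A\times\mb R^k$ by
\[
(b,\kappa)\cdot(a',z)=(a(\kappa,z)\,a'\,b^{-1},\kappa z).
\]
This action is proper and cocompact, and $(x,a',z)\mapsto(a'x,z)$ identifies $(N\times Q)/H$ with $M$.

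Every orbit in $Q$ contains a point $(1,z)$. Its stabilizer consists of the pairs $(a(\kappa,z),\kappa)$ with $\kappa z=z$. This group is finite and acts freely on $N$. Suppose that such a pair acts trivially on $\mf l$. A lift $\gamma\in\Gamma$ of $\kappa$ then acts on $L\times\{z\}$ by a left translation. Conjugation by $\gamma$ on $\Lambda$ is therefore the restriction of an inner automorphism of $L$, and is trivial on $\mf l/[\mf l,\mf l]$. Lemma \ref{lem:fitting} gives $\gamma\in\Lambda$, so $\kappa=1$. Thus Hypothesis \ref{hyp:main} holds, and $M$ bounds by Theorem \ref{thm:main}.
\end{proof}

\end{document}
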